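# Dörfler marking is instance optimal for the Johnson–Nédélec coupling, for every bulk parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** The adaptive Johnson–Nédélec FEM/BEM coupling is known to converge with optimal algebraic rates if the bulk parameter is sufficiently small. We prove that the same algorithm is instance optimal, for every bulk parameter $\theta\in(0,1)$. At every step, its error estimator is bounded by a constant times that of the best mesh with proportionally many bisections. The constant does not depend on the data. The result holds in two and three dimensions and for all polynomial degrees, without mesh grading or coarsening. The argument also gives instance optimality for nonlinear couplings with small $\theta$, and for the Poisson problem in every dimension.

## 1. Setting and results

### 1.1 The method

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded polyhedral Lipschitz domain with connected boundary $\Gamma$. If $d=2$, assume $\operatorname{diam}\Omega<1$. Let $G$ be the fundamental solution of $-\Delta$, and let $V$ and $K$ be the single and double layer operators. We write $\|\cdot\|_Z$ for the $L^2(Z)$ norm and $\langle\cdot,\cdot\rangle$ for the pairing on $\Gamma$.

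Let $X=H^1(\Omega)\times H^{-1/2}(\Gamma)$, with norm $\|\cdot\|$. The data are $f\in L^2(\Omega)$, $g_D\in H^1(\Gamma)$ and $g_N\in L^2(\Gamma)$. For $x=(v,\psi)$ and $x'=(v',\psi')$, put
$$
\begin{aligned}
Wx&=(\tfrac12-K)v+V\psi,\\
b(x,x')&=(\nabla v,\nabla v')_\Omega-\langle\psi,v'\rangle+\langle\psi',Wx\rangle,\\
L(x')&=(f,v')_\Omega+\langle g_N,v'\rangle+\langle\psi',(\tfrac12-K)g_D\rangle .
\end{aligned}
$$
The Johnson–Nédélec formulation of the Laplace transmission problem seeks $u\in X$ with $b(u,\cdot)=L$.

Let $\mathcal T_0$ be a conforming simplicial mesh satisfying the matching condition of [S08]. For $d=2$ this condition can be dropped [KPP]. Let $\mathbb T$ be the set of conforming meshes obtained from $\mathcal T_0$ by newest vertex bisection, and put $N(\mathcal T)=\#\mathcal T-\#\mathcal T_0$.

Fix $p\ge1$ and $q\ge0$. Let $S^p(\mathcal T)$ be the continuous piecewise polynomials of degree $p$ on $\mathcal T$. Let $P^q(\mathcal T)$ be the discontinuous piecewise polynomials of degree $q$ on its boundary facets. The Galerkin solution in $X_{\mathcal T}=S^p(\mathcal T)\times P^q(\mathcal T)$ is denoted by $u_{\mathcal T}$.

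With $h_T=|T|^{1/d}$, the residual indicators are
$$
\begin{aligned}
\eta(T,x)^2={}&h_T^2\|f+\Delta v\|_T^2+h_T\|[\partial_nv]\|_{\partial T\cap\Omega}^2+h_T\|g_N+\psi-\partial_nv\|_{\partial T\cap\Gamma}^2\\
&+h_T\|\nabla_\Gamma((\tfrac12-K)g_D-Wx)\|_{\partial T\cap\Gamma}^2 .
\end{aligned}
$$
For $\mathcal R\subset\mathcal T$, let $\eta_{\mathcal T}(\mathcal R)^2=\sum_{T\in\mathcal R}\eta(T,u_{\mathcal T})^2$, and put $\eta_{\mathcal T}=\eta_{\mathcal T}(\mathcal T)$. We call $\mathcal R$ a *$\theta$-set* if $\eta_{\mathcal T}(\mathcal R)^2\ge\theta\eta_{\mathcal T}^2$.

**Algorithm.** Fix $0<\theta\le\theta'<1$ and $C_{\rm mark}\ge1$. For $\ell=0,1,\dots$:

1. Compute $u_\ell=u_{\mathcal T_\ell}$ and its indicators. Write $\eta_\ell=\eta_{\mathcal T_\ell}$.
2. Choose a $\theta$-set $\mathcal M_\ell\subset\mathcal T_\ell$ such that $\#\mathcal M_\ell\le C_{\rm mark}\#\mathcal R$ for every $\theta'$-set $\mathcal R\subset\mathcal T_\ell$.
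3. Let $\mathcal T_{\ell+1}\in\mathbb T$ be the coarsest refinement of $\mathcal T_\ell$ in which all elements of $\mathcal M_\ell$ are bisected.

The standard algorithm is the case $\theta'=\theta$, $C_{\rm mark}=1$. Allowing $\theta'>\theta$ also covers Dörfler marking with any elementwise equivalent indicators, for example those weighted by $\operatorname{diam}T$ as in [F17].

### 1.2 Previous results

Put $\sigma(n)=\min\{\eta_{\mathcal T}:\mathcal T\in\mathbb T,\ N(\mathcal T)\le n\}$. *Rate optimality* means that, for all $s>0$,
$$
\sup_\ell\,(N(\mathcal T_\ell)+1)^s\eta_\ell\le C(s)\sup_{n\in\mathbb N_0}(n+1)^s\sigma(n).\tag{1}
$$

**The coupling.** Feischl [F17] proved (1) for $d=2$, a bubble-enriched space, mildly graded meshes and small $\theta$. In [F22] he treated standard spaces, including $d=3$, without grading, for $\theta<\theta_\star\le1/2$. To our knowledge this is the best result for the coupling. Its main tool, a relaxed quasi-orthogonality, was simplified by Gantumur [G] and extended to monotone operators by Feischl and Niederkofler [FN].

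**The bulk parameter.** The restriction on $\theta$ cannot be removed using only the axioms of adaptivity of [CFPP], as shown in [DK]. Diening and Storn [DS] recently proved (1) for all $\theta<1$ for the Poisson problem, through a property they call estimator concentration. They verify it for the Ritz projection of the Laplacian, which does not cover non-symmetric or non-local operators.

**Instance optimality.** Diening, Kreuzer and Stevenson [DKS] proved instance optimality of a modified maximum marking strategy for the two-dimensional Poisson problem. See [KS, IP] for extensions in two dimensions, and [Li] for optimal rates of unmodified maximum marking. Another approach adds a coarsening step [BDD, FGN]. We know of no instance optimality result for the standard loop with Dörfler marking, even for the Poisson problem, and of none for a FEM/BEM coupling.

### 1.3 New results

**Theorem 1.** *Let $0<\theta\le\theta'<1$ be arbitrary. There is an integer $C$, depending only on $\Omega,\mathcal T_0,p,q,\theta,\theta'$ and $C_{\rm mark}$, such that for all data and all $\ell\ge0$,*
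$$
\eta_\ell\le C\min\{\eta_{\mathcal T}:\mathcal T\in\mathbb T,\ N(\mathcal T)\le N(\mathcal T_\ell)/C\}.\tag{2}
$$

Since $n+1\le C(\lfloor n/C\rfloor+1)$, estimate (2) implies (1) with $C(s)=C^{1+s}$. Theorem 1 therefore improves [F17, F22] in two ways. It removes the restriction on $\theta$. It also compares each individual mesh with the best mesh of proportional size, whether or not $\sigma$ decays algebraically. As in those papers, accuracy is measured by the estimator, which bounds the error from above, and the Galerkin systems are solved exactly.

**Theorem 2.** *Let $p=1$. Let $\mathfrak A:\mathbb R^d\to\mathbb R^d$ be Lipschitz, with $(\mathfrak A\xi-\mathfrak A\xi')\cdot(\xi-\xi')\ge c_{\mathfrak A}|\xi-\xi'|^2$ for some $c_{\mathfrak A}>1/4$. Replace $\nabla v$ by $\mathfrak A(\nabla v)$ in $b$, and $\partial_nv$ by $\mathfrak A(\nabla v)\cdot n$ in $\eta$. Then there is $\theta_\star>0$ such that (2) holds whenever $\theta'<\theta_\star$. The constants also depend on $\mathfrak A$, but not on the data.*

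**Theorem 3.** *Consider $-\Delta u=f\in L^2(\Omega)$, $u\in H_0^1(\Omega)$, in any dimension $d\ge2$, with Lagrange elements of degree $p$ and the residual estimator. Then (2) holds for all $0<\theta\le\theta'<1$, both for the estimator and for the total error (energy error plus oscillation).*

The proof of Theorem 1 has three new parts:

- a counting argument based on the finest common coarsening of two meshes (Section 2);
- estimator concentration for the coupling (Section 4);
- a bound for the estimator on the finest common coarsening (Section 6).

Throughout, constants hidden in $\lesssim$ and $\simeq$ are independent of the data, the meshes in $\mathbb T$ and all level indices.

## 2. The counting argument

### 2.1 Meshes

We write $\mathcal T\le\widehat{\mathcal T}$ if $\widehat{\mathcal T}$ refines $\mathcal T$. Let $\operatorname{bis}(\mathcal T)$ be the set of simplices that are bisected in passing from $\mathcal T_0$ to $\mathcal T$. It determines $\mathcal T$ and has $N(\mathcal T)$ elements. We use three standard facts [BDD, S08, CKNS, KPP].

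* The meshes in $\mathbb T$ are uniformly shape regular. The simplices of generation $dj$ form a mesh $\mathcal U_j\in\mathbb T$.
* The set $\operatorname{bis}(\mathcal T)\cup\operatorname{bis}(\mathcal T')$ defines a mesh $\mathcal T\vee\mathcal T'\in\mathbb T$.
* The closure estimate $N(\mathcal T_\ell)\le C_{\rm cl}\sum_{i<\ell}\#\mathcal M_i$ holds.

The set $\operatorname{bis}(\mathcal T)\cap\operatorname{bis}(\mathcal T')$ defines the finest common coarsening $\mathcal T\wedge\mathcal T'$, as in [DKS]. By construction,
$$
\mathcal T\wedge\mathcal T'\subset\mathcal T\cup\mathcal T'.\tag{3}
$$
This partition is conforming. Indeed, let $T_1,T_2$ be two of its elements that intersect, with $T_1\in\mathcal T$, say. Since $T_2$ is a union of elements of $\mathcal T$, the set $T_1\cap T_2$ is a convex union of faces of $T_1$. It is therefore a face of $T_1$. By the same argument it is a face of $T_2$.

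### 2.2 An abstract criterion

**Proposition 4.** *Suppose that the indicators have the following properties.*

* **(P1)** *If $\mathcal T\le\widehat{\mathcal T}$, then $\eta_{\widehat{\mathcal T}}\le C_1\eta_{\mathcal T}$.*
* **(P2)** *For every $\varepsilon>0$ there is $n=n(\varepsilon)$ such that $\eta_{\ell+n}\le\varepsilon\eta_\ell$ for all $\ell$.*
* **(P3)** *There are $\kappa,C_3>0$ such that, if $\mathcal T\le\widehat{\mathcal T}$ and $\eta_{\widehat{\mathcal T}}\le\kappa\eta_{\mathcal T}$, then $\mathcal T$ has a $\theta'$-set with at most $C_3(N(\widehat{\mathcal T})-N(\mathcal T))$ elements.*
* **(P4)** *For all $\mathcal T,\mathcal T'\in\mathbb T$, one has $\eta_{\mathcal T\wedge\mathcal T'}\le C_4(\eta_{\mathcal T}+\eta_{\mathcal T'})$.*

*Then (2) holds, with $C$ depending only on $C_1,C_3,C_4,\kappa,n(\cdot),C_{\rm cl}$ and $C_{\rm mark}$.*

*Proof.* Put $\varepsilon=\kappa/(2C_1C_4)$ and $n=n(\varepsilon)$. Suppose that $\mathcal T\in\mathbb T$ satisfies $C_1\eta_{\mathcal T}\le\varepsilon\eta_\ell$. By (P1), $\eta_{\mathcal T}\le\varepsilon\eta_i$ for all $i\le\ell$. For $i<\ell$, define
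$$
\widehat{\mathcal T}_i=\mathcal T_i\vee(\mathcal T\wedge\mathcal T_{i+n}).
$$
By (P1), (P4) and (P2),
$$
\eta_{\widehat{\mathcal T}_i}\le C_1C_4(\eta_{\mathcal T}+\eta_{i+n})\le\kappa\eta_i .
$$
Hence (P3) and the marking rule give
$$
\#\mathcal M_i\le C_{\rm mark}C_3\,\#\Big(\operatorname{bis}(\mathcal T)\cap\big(\operatorname{bis}(\mathcal T_{i+n})\setminus\operatorname{bis}(\mathcal T_i)\big)\Big).
$$
The sets $\operatorname{bis}(\mathcal T_i)$ increase with $i$. So each simplex lies in $\operatorname{bis}(\mathcal T_{i+n})\setminus\operatorname{bis}(\mathcal T_i)$ for at most $n$ values of $i$. Summing over $i<\ell$ and using the closure estimate, we obtain
$$
N(\mathcal T_\ell)\le C'N(\mathcal T),\qquad C'=nC_{\rm cl}C_{\rm mark}C_3 .
$$

Now take an integer $C>\max\{1,C',C_1/\varepsilon\}$, and let $\mathcal T$ be any mesh with $N(\mathcal T)\le N(\mathcal T_\ell)/C$. If $N(\mathcal T_\ell)=0$, then $\mathcal T=\mathcal T_\ell$. Otherwise $N(\mathcal T_\ell)>C'N(\mathcal T)$, so the supposition above fails, and $\eta_\ell\le C\eta_{\mathcal T}$. ∎

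The usual proof of rate optimality [S07, CKNS] compares $\mathcal T_i$ with $\mathcal T_i\vee\mathcal T$, and so charges each step with all bisections of the competitor. Here a step is charged only with those that the algorithm itself performs within the next $n$ steps. This accounting is related in spirit to Zhang's analysis of orthogonal matching pursuit [Z]. Property (P4) is a weak relative of the lower diamond estimate of [DKS].

It remains to verify (P1)–(P4).

## 3. Tools

### 3.1 Quoted results

**(F1)** [C, Ve] For $0\le s\le1$, the operators $V:H^{s-1}(\Gamma)\to H^s(\Gamma)$ and $K:H^s(\Gamma)\to H^s(\Gamma)$ are bounded.

**(F2)** [A13, Section 4] The form
$$
a(x,x')=b(x,x')+\langle1,Wx\rangle\langle1,Wx'\rangle
$$
is bounded and elliptic on $X$. In the setting of Theorem 2, the map $x\mapsto a(x,\cdot)$ is Lipschitz and strongly monotone. On $X$ and on each $X_{\mathcal T}$, the equation $b(x,\cdot)=L$ is equivalent to $a(x,\cdot)=L+L(0,1)\langle1,W\cdot\rangle$.

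**(F3)** [V] For $v\in H^1(\Omega)$,
$$
\inf_{v'\in S^p(\mathcal T)}\|\nabla(v-v')\|_\Omega^2\simeq\sum_{T\in\mathcal T}\inf_{\pi\in\mathbb P_p}\|\nabla(v-\pi)\|_T^2 .
$$
The same holds with zero boundary values for both $v$ and $v'$.

We also use the real interpolation identities $(L^2,H^2)_{1/2,2}=H^1$ on $\Omega$, and $(L^2,H^1)_{1/2,2}=H^{1/2}$ and $(H^{-1},L^2)_{1/2,2}=H^{-1/2}$ on $\Gamma$. The discrete K-method [BL] has the following consequence. Let $\tau_j=2^{-j}$ or $\tau_j=4^{-j}$, and let $M_j$ be linear maps into normed spaces. If $|M_jx|\lesssim\tau_j^{-1/2}\|x\|_{A_0}$ and $|M_jx|\lesssim\tau_j^{1/2}\|x\|_{A_1}$, then
$$
\sum_{j\ge0}|M_jx|^2\lesssim\|x\|_{(A_0,A_1)_{1/2,2}}^2 .\tag{4}
$$

### 3.2 Local operators

In a given mesh, $\omega(Z)$ denotes the union of the closed elements that meet $Z$, and $\omega^m$ denotes the $m$-th iterate. Touching elements have comparable size. Moreover,
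$$
\operatorname{dist}(T,T')\gtrsim h_T\quad\text{for disjoint }T,T'\in\mathcal T.\tag{5}
$$
To see this, consider the sum of the hat functions at the vertices of $T$. It equals $1$ on $T$, vanishes on $T'$, and has Lipschitz constant $\lesssim h_T^{-1}$ on the Lipschitz domain $\Omega$.

Let $I_{\mathcal T}:L^2(\Omega)\to S^p(\mathcal T)$ be the elementwise $L^2$ projection followed by averaging at the Lagrange nodes. It is a projection, and $(I_{\mathcal T}v)|_T$ depends only on $v$ and the mesh in $\omega(T)$. It satisfies the usual estimates [EG]: for $m=1,2$,
$$
\|I_{\mathcal T}v\|_T\lesssim\|v\|_{\omega(T)},\qquad
\|v-I_{\mathcal T}v\|_T+h_T\|\nabla(v-I_{\mathcal T}v)\|_T\lesssim h_T^m\|v\|_{H^m(\omega(T))}.\tag{6}
$$

For a boundary facet $E$, let $h|_E=h_E=\operatorname{diam}E$. Let $\gamma_E$ be the union of the boundary facets that meet $E$, and let $\beta_E$ be the product of the barycentric coordinates of $E$.

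For $g\in L^2(\Gamma)$, define $(B_{\mathcal T}g)|_E\in\beta_E\mathbb P_q(E)$ by the condition $g-B_{\mathcal T}g\perp P^q(\mathcal T)$. Then $B_{\mathcal T}g\in H^1(\Gamma)$, and scaling gives
$$
\|B_{\mathcal T}g\|_E+h_E\|\nabla_\Gamma B_{\mathcal T}g\|_E\lesssim\|g\|_E.\tag{7}
$$
Let $J_{\mathcal T}g$ be the continuous piecewise affine function on $\Gamma$ whose value at a vertex is the mean of $g$ over the adjacent boundary facets. Put
$$
F_{\mathcal T}=J_{\mathcal T}+B_{\mathcal T}(1-J_{\mathcal T}),\qquad Q_{\mathcal T}=F_{\mathcal T}^*,
$$
where the adjoint is taken in $L^2(\Gamma)$. Then $F_{\mathcal T}1=1$, and $(F_{\mathcal T}g)|_E$ depends only on $g$ and the mesh in $\gamma_E$. Scaling and Poincaré's inequality give
$$
\begin{aligned}
\|F_{\mathcal T}g\|_E+h_E\|\nabla_\Gamma F_{\mathcal T}g\|_E&\lesssim\|g\|_{\gamma_E},\\
h_E^{-1}\|g-F_{\mathcal T}g\|_E+\|\nabla_\Gamma F_{\mathcal T}g\|_E&\lesssim\|\nabla_\Gamma g\|_{\gamma_E}.
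\end{aligned}\tag{8}
$$
We have $g-F_{\mathcal T}g\perp P^q(\mathcal T)$ for all $g$, and $F_{\mathcal T}g=0$ if $g\perp P^q(\mathcal T)$. Hence $Q_{\mathcal T}$ is a projection onto $P^q(\mathcal T)$. It maps functions supported in $E$ to functions supported in $\gamma_E$. By (8), interpolation and duality, it is uniformly bounded in $H^{-1/2}(\Gamma)$.

## 4. Concentration of the estimator

This section concerns the linear problem. Define
$$
R_Tx=\big(h_T\Delta v,\ h_T^{1/2}[\partial_nv],\ h_T^{1/2}(\psi-\partial_nv),\ -h_T^{1/2}\nabla_\Gamma Wx\big),
$$
with values in the product of the four $L^2$ spaces that appear in $\eta(T,x)$. Then
$$
|\eta(T,x)-\eta(T,x')|\le\|R_T(x-x')\|.\tag{9}
$$
We show that the sequence $R_T(u_{\widehat{\mathcal T}}-u_{\mathcal T})$ is essentially carried by $O(N(\widehat{\mathcal T})-N(\mathcal T))$ elements. The aim is the same as in [DS], but the method differs. We use compressible matrices and Richardson iteration in a multilevel frame, ideas that come from adaptive wavelet methods [CDD, S03]. Almost banded multilevel matrices for the coupling also appear in [F17].

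### 4.1 A multilevel splitting

Put $t_j=2^{-j}$. A simplex has *level* $j$ if its generation lies in $[dj,dj+d)$. Its diameter is then $\simeq t_j$.

For $S\in\mathcal U_j$, let $O_S$ be the closed ball of radius $\rho t_j$ about the barycentre of $S$. We fix $\rho$ so large that $O_S\supset\omega^3(S)$ in every mesh containing $S$, and that $O_S\supset\overline\Omega$ if $j=0$. Define
$$
Y_S=\{(v,\psi)\in X_{\mathcal U_{j+1}}:\ v,\psi\text{ are supported in }O_S,\ \text{and }\langle\psi,1\rangle=0\text{ if }j\ge1\},
$$
with the Hilbert norm $|(v,\psi)|^2=t_j^{-2}\|v\|_\Omega^2+t_j\|\psi\|_\Gamma^2$.

Let $\Lambda_{\mathcal T}$ be the set of all $S\in\bigcup_j\mathcal U_j$ that are unions of elements of $\mathcal T$. Define the orthogonal sum and the summation map
$$
H_{\mathcal T}=\bigoplus_{S\in\Lambda_{\mathcal T}}(Y_S\cap X_{\mathcal T}),\qquad \Sigma c=\sum_Sc_S\in X_{\mathcal T}.
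$$
If $\mathcal T\le\widehat{\mathcal T}$, then $H_{\mathcal T}\subset H_{\widehat{\mathcal T}}$, and the orthogonal projection onto $H_{\mathcal T}$ is block diagonal.

**Lemma 5.** *Let $\mathcal T\le\widehat{\mathcal T}$ and $x\in X_{\widehat{\mathcal T}}$. There is $c\in H_{\widehat{\mathcal T}}$ with $\Sigma c=x$ and $|c|\lesssim\|x\|$. It can be chosen so that setting $\lesssim N(\widehat{\mathcal T})-N(\mathcal T)$ of its components to zero leaves an element of $H_{\mathcal T}$.*

*Proof.* Let $x=(v,\psi)$ and $\mathcal A_j=\widehat{\mathcal T}\wedge\mathcal U_j$. These meshes increase from $\mathcal T_0$ to $\widehat{\mathcal T}$ in finitely many steps. Write $I_j,F_j,Q_j$ for their operators.

The set $\mathcal D_j=\mathcal A_j\setminus\mathcal A_{j+1}$ is contained in $\mathcal U_j\cap\operatorname{bis}(\widehat{\mathcal T})$. For $S\in\mathcal D_j$ we take patches in $\mathcal A_j$. All elements of $\mathcal A_j$ and $\mathcal A_{j+1}$ in $\omega^3(S)$ have size $\simeq t_j$.

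*Volume part.* The function $v_j=(I_{j+1}-I_j)v$ is supported in $\bigcup_{S\in\mathcal D_j}\omega(S)$. By (6), the operator $I_{j+1}-I_j$ has norm $\lesssim1$ on $L^2$, and norm $\lesssim t_j^2$ from $H^2$ to $L^2$. Thus (4) with $\tau_j=t_j^2$ gives
$$
\sum_jt_j^{-2}\|v_j\|_\Omega^2\lesssim\|v\|_{H^1(\Omega)}^2 .
$$
Expand $v_j$ in the nodal basis of $S^p(\mathcal A_{j+1})$. Assign each node with nonzero coefficient to one $S\in\mathcal D_j$ whose patch $\omega(S)$ contains it. This gives $v_j=\sum_{S\in\mathcal D_j}v_S$, with $v_S$ supported in $\omega^2(S)$ and $\sum_S\|v_S\|_\Omega^2\lesssim\|v_j\|_\Omega^2$.

*Boundary part.* Put $D_j=F_{j+1}-F_j$. For every $g$, the function $D_jg$ vanishes on each boundary facet of $\mathcal A_j$ that meets no $S\in\mathcal D_j$. Assign each vertex of the remaining boundary facets to one $S\in\mathcal D_j$ whose patch contains it. Let $\chi_S$ be the sum of the boundary hat functions of $\mathcal A_j$ at the vertices assigned to $S$, and set
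$$
\psi_S=D_j^*(\chi_S\psi)\in P^q(\mathcal A_{j+1}).
$$
Then $\sum_{S\in\mathcal D_j}\psi_S=(Q_{j+1}-Q_j)\psi$. Each $\psi_S$ is supported in $\omega^3(S)$, and it has mean zero because $D_j1=0$.

For arbitrary $g_S\in L^2(\Gamma)$, we have $\sum_S\langle\psi_S,g_S\rangle=\langle\psi,g\rangle$ with $g=\sum_S\chi_SD_jg_S$. The first line of (8) and bounded overlap give
$$
\|g\|_\Gamma+t_j\|g\|_{H^1(\Gamma)}\lesssim\Big(\sum_S\|g_S\|_\Gamma^2\Big)^{1/2}.
$$
So the linear map $\psi\mapsto(\psi_S)_{S\in\mathcal D_j}\in\ell^2(L^2(\Gamma))$ has norm $\lesssim1$ on $L^2(\Gamma)$, and norm $\lesssim t_j^{-1}$ on $H^{-1}(\Gamma)$. By (4) with $\tau_j=t_j$,
$$
\sum_jt_j\sum_{S\in\mathcal D_j}\|\psi_S\|_\Gamma^2\lesssim\|\psi\|_{H^{-1/2}(\Gamma)}^2 .
$$

Set $c_S=(v_S,\psi_S)$ for $S\in\bigcup_j\mathcal D_j$, and $c_S=0$ otherwise. Add $(I_0v,Q_0\psi)\in X_{\mathcal T_0}$ to one component of level $0$. Then $\Sigma c=x$ and $|c|\lesssim\|x\|$.

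*Counting.* Let $S\in\mathcal D_j$. If every element of $\mathcal A_{j+1}$ in $\omega^3(S)$ is a union of elements of $\mathcal T$, then $S\in\Lambda_{\mathcal T}$ and $c_S\in X_{\mathcal T}$. Otherwise, the parent of one of these elements lies in $\operatorname{bis}(\widehat{\mathcal T})\setminus\operatorname{bis}(\mathcal T)$. This parent has size $\simeq t_j$ and distance $\lesssim t_j$ from $S$. A given simplex therefore arises in this way for only boundedly many pairs $(j,S)$. ∎

### 4.2 Compressibility

Call a block matrix *$m$-sparse* if each column has at most $m$ nonzero entries. Call a family of block matrices *compressible* if it is uniformly bounded and, for each $\varepsilon>0$, there is $m$ such that every member is within $\varepsilon$ of an $m$-sparse matrix in operator norm. Sums and products of compressible families are compressible.

Define block matrices $\mathbf A_{\mathcal T}$ and $\mathbf R_{\mathcal T}$ acting on $H_{\mathcal T}$ by
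$$
(\mathbf A_{\mathcal T}c,c')=a(\Sigma c,\Sigma c'),\qquad \mathbf R_{\mathcal T}c=(R_T\Sigma c)_{T\in\mathcal T}.
$$

**Lemma 6.** *The families $(\mathbf A_{\mathcal T})_{\mathcal T\in\mathbb T}$ and $(\mathbf R_{\mathcal T})_{\mathcal T\in\mathbb T}$ are compressible.*

*Proof.* Write $\mathbf R=\mathbf R_{\mathcal T}$, let $\mathbf B$ be the matrix of the form $b$, and let $\mathbf M$ denote either of the two. Columns are indexed by $S\in\Lambda_{\mathcal T}$. Rows are indexed by $T\in\Lambda_{\mathcal T}$ for $\mathbf B$, and by $T\in\mathcal T$ for $\mathbf R$. Let $\mathbf M_{kj}$ be the submatrix with rows of level $k$ and columns of level $j$.

*Step 1: a single level.* Let $c$ have only components of level $j$, and let $x=(v,\psi)=\Sigma c$. Write $\|\cdot\|_{\partial,j}^2=\sum_{T\in\mathcal U_{j+1}}\|\cdot\|_{\partial T}^2$, and take derivatives elementwise. Then
$$
t_j^{-1/2}\|v\|_\Omega+\|v\|_{\partial,j}+\|\psi\|_{H^{-1}(\Gamma)}+\|Wx\|_\Gamma\lesssim t_j^{1/2}|c|,\tag{10}
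$$
$$
t_j^{1/2}\|\Delta v\|_\Omega+\|\nabla v\|_{\partial,j}+\|\psi\|_\Gamma+\|Wx\|_{H^1(\Gamma)}\lesssim t_j^{-1/2}|c|.\tag{11}
$$
The bounds for $v$ and for $\|\psi\|_\Gamma$ follow from the bounded overlap of the balls $O_S$ and inverse estimates on $\mathcal U_{j+1}$.

The $H^{-1}$ bound is trivial for $j=0$. For $j\ge1$ it follows from $\langle\psi_S,1\rangle=0$, bounded overlap, and the Poincaré inequality
$$
\inf_{\alpha\in\mathbb R}\|g-\alpha\|_{\Gamma\cap O_S}\lesssim t_j\|g\|_{H^1(\Gamma\cap O_S')},
$$
where $O_S'$ is a fixed dilate of $O_S$. The bounds for $Wx$ then follow from (F1) with $s=0$ and $s=1$.

*Step 2: the far field.* Let the column $S$ have level $j$, let the row $T$ have level $k$, and put $\delta=\operatorname{dist}(S,T)$. Assume $\delta\ge8\rho t_j$. If $\mathbf M=\mathbf B$, assume also $\delta\ge8\rho t_k$. Since $\operatorname{diam}\Omega\le2\rho$, this forces $j\ge1$, and for $\mathbf B$ also $k\ge1$.

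For $c_S=(v,\psi)\in Y_S$, the function $Wc_S$ agrees on $\Gamma\setminus O_S$ with the potential
$$
\Psi(\xi)=\int_\Gamma\big(G(\xi-y)\psi(y)-\partial_{n(y)}G(\xi-y)v(y)\big)\,ds_y .
$$
Use $|\nabla^2G(\xi)|\lesssim|\xi|^{-d}$ and $\langle\psi,1\rangle=0$. For $\operatorname{dist}(\xi,O_S)\ge\delta/2$, they give
$$
|\nabla\Psi(\xi)|\lesssim\delta^{-d}\big(t_j\|\psi\|_{L^1(\Gamma)}+\|v\|_{L^1(\Gamma)}\big)\lesssim\delta^{-d}t_j^{d/2}|c_S| .
$$

The local terms of the entry $\mathbf M_{TS}$ vanish. For $\mathbf R$, what remains is
$$
h_T^{1/2}\|\nabla_\Gamma\Psi\|_{\partial T\cap\Gamma}\lesssim t_k^{d/2}\sup_T|\nabla\Psi| .
$$
For $\mathbf B$, tested with $c'_T=(v',\psi')\in Y_T$, what remains is $\langle\psi',\Psi\rangle$. Since $\psi'$ has mean zero, its modulus is $\lesssim t_k^{d/2}|c_T'|\sup_{O_T}|\nabla\Psi|$. In both cases,
$$
\|\mathbf M_{TS}\|\lesssim(t_jt_k)^{d/2}\delta^{-d}.
$$
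Moreover, the entry vanishes unless $\operatorname{dist}(S,\Gamma)\lesssim t_j$ and $\operatorname{dist}(T,\Gamma)\lesssim t_k$.

A ball of radius $s\gtrsim t_j$ meets $\lesssim(s/t_j)^{d-1}$ non-overlapping simplices of level $j$ at distance $\lesssim t_j$ from $\Gamma$. Let $r\ge8\rho t_j$ and $r\gtrsim t_k$, with $r\ge8\rho t_k$ if $\mathbf M=\mathbf B$. Let $\mathbf M_{kj}^{\ge r}$ retain only the entries with $\delta\ge r$. Summing over dyadic shells bounds its row sums by a constant times $(t_jt_k)^{d/2}t_j^{1-d}/r$, and its column sums by a constant times $(t_jt_k)^{d/2}t_k^{1-d}/r$. Schur's test gives
$$
\|\mathbf M_{kj}^{\ge r}\|\lesssim(t_jt_k)^{1/2}/r.\tag{12}
$$

*Step 3: decay across levels.* We claim that
$$
\|\mathbf M_{kj}\|\lesssim2^{-|j-k|/2}.\tag{13}
$$

First consider $\mathbf B$. Let $x=\Sigma c$ and $x'=\Sigma c'$ have single levels $j\le k$. Integrate by parts on $\mathcal U_{j+1}$ and use $\|v'\|_{\partial,j}\le\|v'\|_{\partial,k}$. By (10) and (11),
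$$
|(\nabla v,\nabla v')_\Omega|\le\|\Delta v\|_\Omega\|v'\|_\Omega+\|\nabla v\|_{\partial,j}\|v'\|_{\partial,k}\lesssim(t_k/t_j)^{1/2}|c||c'| .
$$
The boundary terms of $b(x,x')$ and $b(x',x)$ are bounded by
$$
\|\psi\|_\Gamma\big(\|v'\|_\Gamma+\|Wx'\|_\Gamma\big)+\big(\|v\|_{H^1(\Gamma)}+\|Wx\|_{H^1(\Gamma)}\big)\|\psi'\|_{H^{-1}(\Gamma)},
$$
which satisfies the same estimate. This proves (13) for $\mathbf B$.

Now consider $\mathbf R$. The jumps of a function of level $j$ are supported on the facets of $\mathcal U_{j+1}$. Hence (11) gives
$$
\|\mathbf R_{kj}\|\lesssim t_k/t_j+(t_k/t_j)^{1/2}.
$$
This proves (13) for $j\le k+m_0$, where $m_0$ is any fixed number.

Let $j>k+m_0$. A column index $S$ of level $j$ is a union of elements of $\mathcal T$ of size $\lesssim t_j$. If $m_0$ is large, none of these touches an element $T\in\mathcal T$ of level $k$. By (5), $\operatorname{dist}(S,T)\ge c_0t_k$ for a fixed $c_0>0$. Enlarging $m_0$ ensures $c_0t_k\ge8\rho t_j$. Then (12) with $r=c_0t_k$ applies to all of $\mathbf R_{kj}$ and gives (13).

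*Step 4: truncation.* By (13), $\mathbf M$ is uniformly bounded. Given $n\in\mathbb N$ and $\lambda\ge8\rho$, retain only the entries with
$$
|j-k|\le n\quad\text{and}\quad\operatorname{dist}(S,T)<\lambda\max\{t_j,t_k\}.
$$
The number of retained entries per column is bounded in terms of $n$ and $\lambda$. By (12) and (13), the discarded part has norm $\lesssim\lambda^{-1}+2^{-n/2}$. Thus $\mathbf B$ and $\mathbf R$ are compressible.

Finally, $\mathbf A_{\mathcal T}=\mathbf B+z\otimes z$, where $(z,c)=\langle1,W\Sigma c\rangle$. By (10), the level $j$ part of $z$ has norm $\lesssim2^{-j/2}$. Truncating $z$ after level $n$ changes $z\otimes z$ by $\lesssim2^{-n/2}$ and leaves at most $\sum_{j\le n}\#\mathcal U_j$ nonzero rows. So $z\otimes z$ is compressible as well. ∎

By ellipticity, $\|\Sigma c\|^2\lesssim(\mathbf A_{\mathcal T}c,c)\lesssim|c|^2$. Together with Lemma 5, this gives
$$
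\|x\|_{H_{\mathcal T}}:=\min\{|c|:c\in H_{\mathcal T},\ \Sigma c=x\}\simeq\|x\|\qquad(x\in X_{\mathcal T}).\tag{14}
$$
Since $\mathbf R_{\mathcal T}$ is uniformly bounded, we also recover the known inverse estimate [A17]
$$
\sum_{T\in\mathcal T}\|R_Tx\|^2\lesssim\|x\|^2\qquad(x\in X_{\mathcal T}).\tag{15}
$$

### 4.3 Concentration

**Proposition 7.** *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Let $\mathcal T\le\widehat{\mathcal T}$, and let $w\in X_{\widehat{\mathcal T}}$ satisfy $a(w,y)=0$ for all $y\in X_{\mathcal T}$. Then there is $\mathcal S\subset\widehat{\mathcal T}$ with*
$$
\#\mathcal S\le C_\varepsilon\big(N(\widehat{\mathcal T})-N(\mathcal T)\big),\qquad\sum_{T\in\widehat{\mathcal T}\setminus\mathcal S}\|R_Tw\|^2\le\varepsilon^2\|w\|^2 .
$$

*Proof.* Apply Lemma 5 to $w$, and let $c^0\in H_{\widehat{\mathcal T}}$ consist of the exceptional components. Then $c^0$ has $\lesssim N(\widehat{\mathcal T})-N(\mathcal T)$ nonzero components, and
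$$
\Sigma c^0=w+e^0,\qquad e^0\in X_{\mathcal T},\qquad |c^0|+\|e^0\|\lesssim\|w\| .
$$

The quotient norm in (14) comes from an inner product $(\cdot,\cdot)_*$ on $X_{\mathcal T}$. Define $A:X_{\mathcal T}\to X_{\mathcal T}$ by $(Ae,y)_*=a(e,y)$. By (F2) and (14), $A$ is uniformly bounded and elliptic. Hence there are mesh-independent $\tau>0$ and $\mu<1$ such that $1-\tau A$ has norm at most $\mu$ in the quotient norm.

Let $\mathbf P:H_{\widehat{\mathcal T}}\to H_{\mathcal T}$ be the orthogonal projection, and write $\mathbf A=\mathbf A_{\widehat{\mathcal T}}$. Suppose that $c\in H_{\widehat{\mathcal T}}$ satisfies $\Sigma c=w+e$ with $e\in X_{\mathcal T}$. Then
$$
(\mathbf P\mathbf Ac,c')=a(e,\Sigma c')\qquad\text{for all }c'\in H_{\mathcal T}.
$$
In particular, $\mathbf P\mathbf Ac$ is orthogonal to the kernel of $\Sigma$ in $H_{\mathcal T}$. The left side therefore equals $(\Sigma\mathbf P\mathbf Ac,\Sigma c')_*$, and so $\Sigma\mathbf P\mathbf Ac=Ae$. By induction,
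$$
\Sigma(1-\tau\mathbf P\mathbf A)^nc^0=w+(1-\tau A)^ne^0 .
$$
With (14), and (15) on $\widehat{\mathcal T}$, this yields
$$
\big\|(R_Tw)_{T\in\widehat{\mathcal T}}-\mathbf R_{\widehat{\mathcal T}}(1-\tau\mathbf P\mathbf A)^nc^0\big\|\lesssim\mu^n\|w\| .
$$
Fix $n$, independently of the meshes, so that the left side is at most $\frac\varepsilon2\|w\|$.

Since $\mathbf P$ is $1$-sparse, Lemma 6 shows that the matrices $\mathbf R_{\widehat{\mathcal T}}(1-\tau\mathbf P\mathbf A)^n$ form a compressible family. So there is an $m$-sparse matrix $\mathbf M$, with $m$ independent of the meshes and of $w$, such that
$$
\|(R_Tw)_{T\in\widehat{\mathcal T}}-\mathbf Mc^0\|\le\varepsilon\|w\| .
$$
Let $\mathcal S$ be the support of $\mathbf Mc^0$. Its cardinality is at most $m$ times the number of nonzero components of $c^0$. ∎

## 5. Proof of (P1), (P2) and (P3)

Properties (P1) and (P2) are known for the linear coupling [F22]. We include short proofs because Sections 5.1 and 5.2 then also cover Theorem 2.

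### 5.1 Stability and reliability

For $x,x'\in X_{\mathcal T}$, (9) and (15) give
$$
\sum_{T\in\mathcal T}|\eta(T,x)-\eta(T,x')|^2\lesssim\|x-x'\|^2.\tag{16}
$$
This remains true in the setting of Theorem 2. The terms involving $\psi$ and $W$ are controlled by (15), applied to $(0,\psi-\psi')$ and to $x-x'$. The flux terms are controlled by
$$
h_T\|\mathfrak A(\nabla v)-\mathfrak A(\nabla v')\|_{\partial T}^2\lesssim\|\nabla(v-v')\|_T^2 .
$$

By (F2), the residual
$$
r_{\mathcal T}=a(u,\cdot)-a(u_{\mathcal T},\cdot)=L-b(u_{\mathcal T},\cdot)
$$
vanishes on $X_{\mathcal T}$. We also have the Céa estimates
$$
\|u_{\mathcal T'}-u_{\mathcal T}\|\lesssim\|u_{\mathcal T''}-u_{\mathcal T}\|\lesssim\|u-u_{\mathcal T}\|\lesssim\operatorname{dist}(u,X_{\mathcal T})\qquad(\mathcal T\le\mathcal T'\le\mathcal T'').\tag{17}
$$

**Lemma 8.** *One has $\|u-u_{\mathcal T}\|\lesssim\eta_{\mathcal T}$. For $\mathcal T\le\widehat{\mathcal T}$, there is a set $\mathcal R$ with $\mathcal T\setminus\widehat{\mathcal T}\subset\mathcal R\subset\mathcal T$ such that $\#\mathcal R\lesssim\#(\mathcal T\setminus\widehat{\mathcal T})$ and $\|u_{\widehat{\mathcal T}}-u_{\mathcal T}\|\lesssim\eta_{\mathcal T}(\mathcal R)$.*

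*Proof.* For $j\in\mathbb Z$, let $\zeta_j$ be the sum of the boundary hat functions whose support has diameter in $(2^{-j-1},2^{-j}]$. These functions form a partition of unity. For $g\in H^1(\Gamma)$, the J-method of interpolation [BL] gives
$$
\|g\|_{H^{1/2}(\Gamma)}^2\lesssim\sum_j\big(2^j\|\zeta_jg\|_\Gamma^2+2^{-j}\|\zeta_jg\|_{H^1(\Gamma)}^2\big)\lesssim\|h^{-1/2}g\|_\Gamma^2+\|h^{1/2}\nabla_\Gamma g\|_\Gamma^2.\tag{18}
$$

The function $g_{\mathcal T}=(\frac12-K)g_D-Wu_{\mathcal T}$ is orthogonal to $P^q(\mathcal T)$. Hence $\|g_{\mathcal T}\|_E\lesssim h_E\|\nabla_\Gamma g_{\mathcal T}\|_E$ on each boundary facet. For $y=(v,\psi)$, we have
$$
r_{\mathcal T}(y)=r_{\mathcal T}(v-I_{\mathcal T}v,0)+\langle\psi,g_{\mathcal T}\rangle .
$$
Elementwise integration by parts, the trace inequality and (6) bound the first term by a constant times $\eta_{\mathcal T}\|y\|$. Estimate (18) does the same for the second. Taking $y=u-u_{\mathcal T}$ proves the first claim.

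Now take $y=u_{\widehat{\mathcal T}}-u_{\mathcal T}$. Let $Z$ be the union of the elements of $\mathcal T\setminus\widehat{\mathcal T}$, and let $\mathcal R$ consist of the elements of $\mathcal T$ in $\omega^2(Z)$. Both $v-I_{\mathcal T}v$ and $\psi-Q_{\mathcal T}\psi$ are supported in $\omega(Z)$. Let $\chi$ be the sum of the boundary hat functions at the vertices in $\omega(Z)$. Then
$$
\langle\psi,g_{\mathcal T}\rangle=\langle\psi-Q_{\mathcal T}\psi,\chi g_{\mathcal T}\rangle .
$$
The same estimates, with (18) applied to $\chi g_{\mathcal T}$, give $\|y\|^2\lesssim r_{\mathcal T}(y)\lesssim\eta_{\mathcal T}(\mathcal R)\|y\|$. ∎

### 5.2 Properties (P1) and (P2)

Each bisection reduces $h_T$ by the factor $2^{-1/d}$, and $u_{\mathcal T}$ has no jumps inside the elements of $\mathcal T$. Together with (16), this gives, for $\mathcal T\le\widehat{\mathcal T}$,
$$
\eta_{\widehat{\mathcal T}}\le\big(\eta_{\mathcal T}^2-(1-2^{-1/d})\eta_{\mathcal T}(\mathcal T\setminus\widehat{\mathcal T})^2\big)^{1/2}+C\|u_{\widehat{\mathcal T}}-u_{\mathcal T}\| .
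$$
Property (P1) follows from this, (17) and Lemma 8. With the marking rule and Young's inequality, we also obtain $\nu<1$ such that
$$
\eta_{i+1}^2\le\nu\eta_i^2+C\|u_{i+1}-u_i\|^2.\tag{19}
$$

For (P2) we need only a weak form of the quasi-orthogonality of [F22, FN]. It follows from Hilbert's inequality. Write $r_i=r_{\mathcal T_i}$, and let $\ell\le i,m<\ell+2n$. If $m<i$, then $r_i(u_m-u_\ell)=0$. If $m>i$, then (F2) and (17) give
$$
r_i(u_m-u_\ell)=(r_i-r_m)(u_m-u_i)\gtrsim\|u_m-u_i\|^2\gtrsim\|u_{i+1}-u_i\|^2 .
$$
The matrix with entries $1/(m-i)$ and zero diagonal has norm at most $\pi$ on $\ell^2$, and hence also on Hilbert space valued sequences. Since $\|r_i\|_{X^*}+\|u_m-u_\ell\|\lesssim\eta_\ell$, we obtain
$$
\log(n+1)\sum_{i=\ell}^{\ell+n-1}\|u_{i+1}-u_i\|^2\lesssim\sum_{i\ne m}\frac{r_i(u_m-u_\ell)}{m-i}\lesssim n\,\eta_\ell^2 .
$$
Using (P1) and summing (19), we conclude that
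$$
n\,\eta_{\ell+n}^2\lesssim\sum_{i=\ell+1}^{\ell+n}\eta_i^2\lesssim\Big(1+\frac n{\log(n+1)}\Big)\eta_\ell^2 .
$$
This proves (P2), with $n(\varepsilon)$ independent of the data.

### 5.3 Property (P3) for every $\theta'<1$

Consider the linear problem. Apply Proposition 7 to $w=u_{\widehat{\mathcal T}}-u_{\mathcal T}$, and put
$$
\mathcal R=(\mathcal T\setminus\widehat{\mathcal T})\cup(\mathcal T\cap\mathcal S).
$$
Then $\#\mathcal R\le(1+C_\varepsilon)(N(\widehat{\mathcal T})-N(\mathcal T))$ and $\mathcal T\setminus\mathcal R\subset\widehat{\mathcal T}\setminus\mathcal S$.

If $\eta_{\widehat{\mathcal T}}\le\kappa\eta_{\mathcal T}$, then (9), (17) and Lemma 8 give
$$
\eta_{\mathcal T}(\mathcal T\setminus\mathcal R)\le\eta_{\widehat{\mathcal T}}+\varepsilon\|w\|\le(\kappa+C\varepsilon)\eta_{\mathcal T},
$$
where $C$ does not depend on $\varepsilon$. Choose $\kappa,\varepsilon>0$ with $(\kappa+C\varepsilon)^2\le1-\theta'$. Then $\mathcal R$ is a $\theta'$-set, which proves (P3).

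## 6. Proof of (P4)

Let $\mathcal T,\mathcal T'\in\mathbb T$ and $\mathcal T_*=\mathcal T\wedge\mathcal T'$. We mark objects belonging to $\mathcal T_*$ with the subscript $*$.

**Lemma 9.** *For $x\in X_{\mathcal T}$ and $x'\in X_{\mathcal T'}$, one has $\operatorname{dist}(x,X_*)\lesssim\|x-x'\|$.*

*Proof.* Let $x=(v,\psi)$ and $x'=(v',\psi')$.

*Volume part.* By (3), on each element of $\mathcal T_*$ at least one of $v$ and $v'$ is a polynomial of degree at most $p$. So (F3) gives $v_*\in S^p(\mathcal T_*)$ with
$$
\|\nabla(v-v_*)\|_\Omega\lesssim\|\nabla(v-v')\|_\Omega .
$$
After adding a constant to $v_*$, Poincaré's inequality gives the same bound for $\|v-v_*\|_{H^1(\Omega)}$.

*Boundary part.* The $H^{-1/2}$ norm is not local, so we argue by duality. Let $\Gamma_2$ be the union of the closed boundary facets common to $\mathcal T_*$ and $\mathcal T$. Let $\Gamma_1$ be the union of the other boundary facets of $\mathcal T_*$. By (3), these are facets of $\mathcal T'$. Hence
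$$
1_{\Gamma_2}\psi+1_{\Gamma_1}\psi'\in P^q(\mathcal T_*),\qquad1_{\Gamma_1}(\psi-\psi')\in P^q(\mathcal T).\tag{20}
$$

Let $\chi$ be continuous and piecewise affine on the boundary mesh of $\mathcal T$, with value $0$ at the vertices in $\Gamma_2$ and value $1$ at all other vertices. Define
$$
\Xi g=\chi g+B_{\mathcal T}\big((1_{\Gamma_1}-\chi)g\big).
$$
Then
$$
\Xi g=0\ \text{ on }\Gamma_2,\qquad\Xi g-1_{\Gamma_1}g\perp P^q(\mathcal T).\tag{21}
$$

The functions $\nabla_\Gamma\chi$ and $1_{\Gamma_1}-\chi$ vanish almost everywhere, except on those facets $E\subset\Gamma_1$ of $\mathcal T$ that touch a facet $E_2\subset\Gamma_2$. For such an $E$, let $E_*\supset E$ be the facet of $\mathcal T_*$ that contains it. The facet $E_2$ belongs to both meshes and touches both $E$ and $E_*$. Therefore $h_E\simeq h_{E_2}\simeq h_{E_*}$. With (7), it follows that
$$
\|\Xi g\|_\Gamma\lesssim\|g\|_\Gamma,\qquad\|\nabla_\Gamma\Xi g\|_\Gamma\lesssim\|\nabla_\Gamma g\|_\Gamma+\|h_*^{-1}g\|_\Gamma .
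$$
By (8), the operator $\Xi(1-F_*)$ is uniformly bounded on $L^2(\Gamma)$ and on $H^1(\Gamma)$. It is therefore uniformly bounded on $H^{1/2}(\Gamma)$.

Let $g\in H^{1/2}(\Gamma)$. The function $\tilde g=(1-F_*)g$ is orthogonal to $P^q(\mathcal T_*)$. By (20) and (21),
$$
\langle\psi-Q_*\psi,g\rangle=\langle\psi,\tilde g\rangle=\int_{\Gamma_1}(\psi-\psi')\tilde g\,ds=\langle\psi-\psi',\Xi(1-F_*)g\rangle .
$$
Thus $\|\psi-Q_*\psi\|_{H^{-1/2}(\Gamma)}\lesssim\|\psi-\psi'\|_{H^{-1/2}(\Gamma)}$. ∎

By (17), Lemma 9 and Lemma 8,
$$
\|u-u_*\|\lesssim\|u-u_{\mathcal T}\|+\|u_{\mathcal T}-u_{\mathcal T'}\|\lesssim\eta_{\mathcal T}+\eta_{\mathcal T'} .
$$
Since $u_*\in X_{\mathcal T}$, estimate (16) gives
$$
\eta_{\mathcal T_*}(\mathcal T_*\cap\mathcal T)\le\eta_{\mathcal T}+C\|u_{\mathcal T}-u_*\|\lesssim\eta_{\mathcal T}+\eta_{\mathcal T'} .
$$
The same bound holds on $\mathcal T_*\cap\mathcal T'$. By (3), these two sets cover $\mathcal T_*$. This proves (P4), in the settings of both Theorem 1 and Theorem 2.

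## 7. Proofs of the theorems

**Proof of Theorem 1.** Sections 5 and 6 establish (P1)–(P4) with constants independent of the data. Proposition 4 gives (2). ∎

**Proof of Theorem 2.** Properties (P1), (P2) and (P4) were proved for this setting in Sections 5.2 and 6. For (P3) we use the classical argument of [S07, CKNS]. With $\mathcal R$ from Lemma 8, estimate (16) gives
$$
\eta_{\mathcal T}\le\eta_{\mathcal T}(\mathcal R)+\eta_{\widehat{\mathcal T}}+C\|u_{\widehat{\mathcal T}}-u_{\mathcal T}\|\le C_\star\,\eta_{\mathcal T}(\mathcal R)+\eta_{\widehat{\mathcal T}} .
$$
So (P3) holds for $\theta'<\theta_\star:=C_\star^{-2}$, with $\kappa=1-C_\star\sqrt{\theta'}$. Proposition 4 applies. ∎

Proposition 7 uses linearity, and we do not know whether Theorem 2 holds for all $\theta'<1$.

**Proof of Theorem 3.** Section 2 is valid in every dimension. By reliability and efficiency, the estimator is equivalent to the total error:
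$$
\eta_{\mathcal T}^2\simeq\|\nabla(u-u_{\mathcal T})\|_\Omega^2+\sum_{T\in\mathcal T}h_T^2\inf_{\pi\in\mathbb P_{p-1}}\|f-\pi\|_T^2 .
$$
The right side does not increase under refinement, which gives (P1). Property (P2) follows from the linear convergence proved in [CKNS] for every $\theta>0$. Property (P3) is classical for small $\theta'$ [CKNS]. For every $\theta'<1$, it is exactly the extended comparison lemma that Diening and Storn [DS] prove for this problem.

By (F3), $\eta_{\mathcal T}^2\simeq\sum_{T\in\mathcal T}e(T)$, where
$$
e(T)=\inf_{\pi\in\mathbb P_p}\|\nabla(u-\pi)\|_T^2+h_T^2\inf_{\pi\in\mathbb P_{p-1}}\|f-\pi\|_T^2 .
$$
This quantity depends on $T$ but not on the mesh containing it. Hence (3) implies (P4), and Proposition 4 applies. ∎

## References

[A13] M. Aurada, M. Feischl, T. Führer, M. Karkulik, J. M. Melenk, D. Praetorius, Classical FEM-BEM coupling methods: nonlinearities, well-posedness, and adaptivity, *Comput. Mech.* 51 (2013).

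[A17] M. Aurada, M. Feischl, T. Führer, M. Karkulik, J. M. Melenk, D. Praetorius, Local inverse estimates for non-local boundary integral operators, *Math. Comp.* 86 (2017).

[BDD] P. Binev, W. Dahmen, R. DeVore, Adaptive finite element methods with convergence rates, *Numer. Math.* 97 (2004).

[BL] J. Bergh, J. Löfström, *Interpolation Spaces*, Springer, 1976.

[C] M. Costabel, Boundary integral operators on Lipschitz domains: elementary results, *SIAM J. Math. Anal.* 19 (1988).

[CDD] A. Cohen, W. Dahmen, R. DeVore, Adaptive wavelet methods II: beyond the elliptic case, *Found. Comput. Math.* 2 (2002).

[CFPP] C. Carstensen, M. Feischl, M. Page, D. Praetorius, Axioms of adaptivity, *Comput. Math. Appl.* 67 (2014).

[CKNS] J. M. Cascón, C. Kreuzer, R. H. Nochetto, K. G. Siebert, Quasi-optimal convergence rate for an adaptive finite element method, *SIAM J. Numer. Anal.* 46 (2008).

[DK] L. Diening, C. Kreuzer, On the threshold condition for Dörfler marking, *Comput. Methods Appl. Math.* 21 (2021).

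[DKS] L. Diening, C. Kreuzer, R. Stevenson, Instance optimality of the adaptive maximum strategy, *Found. Comput. Math.* 16 (2016).

[DS] L. Diening, J. Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719.

[EG] A. Ern, J.-L. Guermond, Finite element quasi-interpolation and best approximation, *ESAIM Math. Model. Numer. Anal.* 51 (2017).

[F17] M. Feischl, Optimal adaptivity for non-symmetric FEM/BEM coupling, arXiv:1710.06082.

[F22] M. Feischl, Inf-sup stability implies quasi-orthogonality, *Math. Comp.* 91 (2022).

[FGN] M. Feischl, B. Gräßle, D. Niederkofler, Instance optimality of a space-time adaptive Radau method, arXiv:2611.40978.

[FN] M. Feischl, D. Niederkofler, Quasi-orthogonality is a geometric property, arXiv:2611.25919.

[G] T. Gantumur, Projection geometry and relaxed quasi-orthogonality for inf-sup stable Galerkin methods, arXiv:2609.16265.

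[IP] M. Innerberger, D. Praetorius, Instance-optimal goal-oriented adaptivity, *Comput. Methods Appl. Math.* 21 (2021).

[KPP] M. Karkulik, D. Pavlicek, D. Praetorius, On 2D newest vertex bisection: optimality of mesh-closure and $H^1$-stability of $L_2$-projection, *Constr. Approx.* 38 (2013).

[KS] C. Kreuzer, M. Schedensack, Instance optimal Crouzeix–Raviart adaptive finite element methods for the Poisson and Stokes problems, *IMA J. Numer. Anal.* 36 (2016).

[Li] Y. Li, Rate optimality of AFEM with maximum marking, arXiv:2611.03387.

[S03] R. Stevenson, Adaptive solution of operator equations using wavelet frames, *SIAM J. Numer. Anal.* 41 (2003).

[S07] R. Stevenson, Optimality of a standard adaptive finite element method, *Found. Comput. Math.* 7 (2007).

[S08] R. Stevenson, The completion of locally refined simplicial partitions created by bisection, *Math. Comp.* 77 (2008).

[V] A. Veeser, Approximating gradients with continuous piecewise polynomial functions, *Found. Comput. Math.* 16 (2016).

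[Ve] G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, *J. Funct. Anal.* 59 (1984).

[Z] T. Zhang, Sparse recovery with orthogonal matching pursuit under RIP, *IEEE Trans. Inform. Theory* 57 (2011).
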